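# Normal toric ideals of fixed dimension admit no Gröbner degree bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sturmfels conjectured that the toric ideal of a normal lattice polytope of dimension $d$ has a Gröbner basis of degree at most $d+1$. We show that no bound in terms of $d$ exists. For every $N$ we construct a normal six-dimensional polytope whose toric ring is Koszul, while every Gröbner basis of its toric ideal contains an element of degree greater than $N$. Consequently there are normal toric ideals with no Cohen–Macaulay monomial initial ideal.

## 1. Introduction

Let $P\subset\mathbb R^d$ be a $d$-dimensional lattice polytope, $K$ a field, and $S=K[x_p:p\in P\cap\mathbb Z^d]$. The *multidegree* of $x_{p_1}\cdots x_{p_k}$ is $(k,p_1+\dots+p_k)$. The toric ideal $I_P$ is spanned by the differences of monomials of equal multidegree, and $K[P]=S/I_P$. Given a term order, a monomial is *standard* if it is the smallest one of its multidegree. The nonstandard monomials span the initial ideal.

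We call $P$ *normal* if every lattice point of $kP$ is a sum of $k$ lattice points of $P$, for all $k\geq 1$. Then $K[P]$ is Cohen–Macaulay by Hochster's theorem, and $I_P$ is generated in degrees at most $d+1=\dim K[P]$ [S1, Theorem 13.14]. Sturmfels asked whether both properties pass to some initial ideal. We follow the formulation in [OT].

**Conjecture A** ([S2, Conjecture 2.8]). If $P$ is normal, then $I_P$ has a Gröbner basis of degree at most $d+1$. No change of coordinates is allowed.

**Question B.** Does every normal toric ideal, or even every Cohen–Macaulay toric ideal, have a Cohen–Macaulay monomial initial ideal?

The affirmative answer to Question B is recorded as a longstanding conjecture in [DHS].

### Previous results

Both statements hold when $P$ has a regular unimodular triangulation (see [S1, Proposition 13.15] and [OT]), and hence for $d\le2$. Hoşten and Thomas [HT] introduced the larger class of *$\Delta$-normal* configurations, which have a regular triangulation into normal cells. They showed that these have an initial ideal without embedded primes. O'Shea and Thomas [OT] proved Conjecture A and answered Question B affirmatively for this class. Dueck, Hoşten and Sturmfels [DHS] settled normal toric ideals of codimension two.

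The known negative results exclude squarefree or quadratic initial ideals. There are normal polytopes without regular unimodular triangulations [OH1], and Koszul toric rings without quadratic Gröbner bases [OH2]. In 2026 the Fano matroid polytope was shown to have no quadratic Gröbner basis [BCLLM, DFMR], and Morales [M] found further normal examples among $0/1$-polytopes. To our knowledge, Conjecture A and Question B have remained open, as has the existence of any degree bound depending only on $d$.

### New results

**Theorem 1.** For every $N\ge1$ there is a six-dimensional lattice polytope $P$ such that, over every field:

1. $P$ is normal.
2. For every term order, the initial ideal of $I_P$ has a minimal generator of degree at least $N+2$.
3. $K[P]$ is Koszul. In particular, $I_P$ is generated by quadrics.

**Corollary 2.** For every $d\ge6$, Conjecture A is false, and it remains false with $d+1$ replaced by any function of $d$. For every $d\ge6$ there is a normal $d$-polytope whose toric ideal has no Cohen–Macaulay monomial initial ideal.

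*Proof.* Taking a lattice pyramid preserves normality and adjoins a free variable to $K[P]$. So Theorem 1 holds in every dimension $d\ge6$.

The Hilbert series of $S/\operatorname{in}(I_P)$ is the Ehrhart series $h^*(t)/(1-t)^{d+1}$, and $\deg h^*\le d$. If this ring is Cohen–Macaulay, its regularity is $\deg h^*$, so $\operatorname{in}(I_P)$ is generated in degrees at most $d+1$. Now take $N\ge d$. ∎

### Method

We use the two main tools of [HT].

The first is to certify normality cell by cell in a regular subdivision, as $\Delta$-normality does. Our polytope is fibred in polygons over a four-dimensional base. The cells of the base are unimodular simplices and iterated pyramids over unit squares. The squares are the departure from [HT], and they form a closed cycle.

The second is Gomory's group relaxation along a face of a regular triangulation: the variables of that face may take negative exponents. We use it to give a cost to every lattice point in a closed necklace of polygons. The polygon with the largest minimum cost has two cheaper neighbours. Its cheapest point is far from at least one of them, and this forces a Gröbner basis element of large degree. A cyclic obstruction of a similar kind, used to rule out regular unimodular triangulations, appears in [OH1].

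Sections 2–6 are elementary and prove parts 1 and 2, and hence Corollary 2. Section 7 proves part 3. No computer calculation is used.

## 2. Corner polygons

For $a,b\in\mathbb N=\{0,1,\dots\}$ let $T(a,b)=\operatorname{conv}\{(0,0),(a,0),(0,b)\}$. A *corner polygon* is a lattice translate of a Minkowski sum of such (possibly degenerate) triangles. Lattice points and axis-parallel lattice segments and rectangles are corner polygons. We call these *boxes*.

**Lemma 3.** If $X_1,\dots,X_k$ are corner polygons, every lattice point of $X_1+\dots+X_k$ is a sum of lattice points, one from each $X_i$.

*Proof.* It suffices to treat triangles $T_\alpha=T(a_\alpha,b_\alpha)$. Number them so that $b_\alpha/a_\alpha$ is nondecreasing, where the ratio is $\infty$ if $a_\alpha=0$. For $q\in\mathbb N^2$, let $\gamma_\alpha(q)$ be the lexicographically largest lattice point $z\in T_\alpha$ with $z\le q$ coordinatewise. The lemma follows by induction from this claim.

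> **(G)** Let $Y$ be a Minkowski sum of triangles $T_\beta$ with $\beta\ge\alpha$, repetitions allowed. If $q$ is a lattice point of $T_\alpha+Y$, then $q-\gamma_\alpha(q)\in Y$.

Write $q=z+\sum_i z^i$, where $z\in T_\alpha$ and the $z^i$ are real points of the summands of $Y$. Choose the first coordinate $z_1$ as large as possible.

Suppose $z_1<a_\alpha$ and $z^i_1>0$ for some $i$. Transfer from $z^i$ to $z$ a small positive multiple of $(1,0)$ if $z_2=0$, and of $(1,-b_\alpha/a_\alpha)$ if $z_2>0$. By the ordering of the ratios, both points stay in their triangles. This contradicts maximality.

So either $z_1=a_\alpha>0$, or all $z^i_1$ vanish. (The latter is automatic if $a_\alpha=0$.) In the first case $z=(a_\alpha,0)=\gamma_\alpha(q)$, and we are done. In the second case $z_1=q_1$, so $\gamma_\alpha(q)=(q_1,c)$ with $\lfloor z_2\rfloor\le c\le q_2$. Hence $0\le q_2-c\le\lceil q_2-z_2\rceil$. The polygon $Y$ meets the vertical axis in a lattice segment containing $0$ and $(0,q_2-z_2)$. It therefore contains $(0,q_2-c)$. ∎

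## 3. A necklace of polygons

A *symmetry* means a signed permutation of the two coordinates of $\mathbb R^2$. Symmetries take boxes to boxes.

**Lemma 4.** For every integer $L\ge1$ there are an even $m\ge16$, an integer $\rho\ge1$, and lattice polygons $Z_j\subset[-\rho,\rho]^2$, $j\in\mathbb Z/m$, with the following properties. Put $Q_j=\operatorname{conv}(Z_j\cup Z_{j+1})$ and $D_j=Z_j\cap Z_{j+1}$.

- **(a)** After a symmetry depending on $j$, all of $Z_j,Z_{j+1},Q_j,D_j$ are corner polygons.
- **(b)** Every lattice point of $Q_j$ lies in $Z_j\cup Z_{j+1}$.
- **(c)** The $\ell_\infty$-distance between $Z_{j-1}$ and $Z_{j+1}$ is at least $L$.
- **(d)** If $Y$ is a Minkowski sum of boxes and copies of $Z_j$ and $Z_{j+1}$, then for all $k\ge1$,
$$(Y+kZ_j)\cap(Y+kZ_{j+1})=Y+kD_j.$$

*Proof.* Let $0/1=\beta_0/\alpha_0<\dots<\beta_s/\alpha_s=1/1$ be the Farey sequence of order $L$, and put $f_i=(\alpha_i,\beta_i)$. Recall that $\det(f_i,f_{i+1})=1$ and $\alpha_i+\alpha_{i+1}>L$. Take the vectors
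$$Lf_0,\quad f_0+f_1,\quad Lf_1,\quad f_1+f_2,\quad\dots,\quad Lf_s$$
together with their images under all symmetries. The resulting set consists of $m=16s$ vectors with distinct directions and sum zero. In cyclic order they are the edge vectors of a convex lattice polygon $\Gamma$, with edges $E_j$. Every edge has $\ell_\infty$-length at least $L$.

The primitive directions of two consecutive edges form a lattice basis, and one of the two edges is primitive. So the triangle $\operatorname{conv}(E_j\cup E_{j+1})$ is lattice equivalent to $T(L,1)$, with $E_j$ and $E_{j+1}$ as its legs. Thus
$$\operatorname{conv}(E_j\cup E_{j+1})\cap\mathbb Z^2\subset E_j\cup E_{j+1}.\tag{1}$$

Choose $\rho$ so that $\Gamma$ lies in the interior of $[-\rho,\rho]^2$. Let $C_j$ be the cone generated by those of $\pm e_1,\pm e_2$ that have the largest inner product with the outer normal of $E_j$. It is a quadrant if $E_j$ has slope $\pm1$, and a ray otherwise. Define
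$$Z_j=(E_j+C_j)\cap[-\rho,\rho]^2.$$
In words, we sweep each edge away from $\Gamma$ to the boundary of the square.

*(a) and (b).* After a symmetry, two given consecutive edges lie on the lower boundary of $\Gamma$ and have slopes in $[-1,0]$. Call them $[p,q]$ and $[q,r]$, with $p_1<q_1<r_1$, and call their polygons $Z$ and $Z'$. Then $p_2>q_2\ge r_2$, and only $[p,q]$ can have slope $-1$. Put $\ell=-\rho$ if it does, and $\ell=p_1$ otherwise. Then
$$\begin{aligned}
Z&=[\ell,p_1]\times[-\rho,q_2]+T(q_1-p_1,\,p_2-q_2),\\
Z'&=\{q_1\}\times[-\rho,r_2]+T(r_1-q_1,\,q_2-r_2),\\
Q_j&=[\ell,p_1]\times[-\rho,r_2]+T(r_1-p_1,\,p_2-r_2),\\
D_j&=\{q_1\}\times[-\rho,q_2].
\end{aligned}$$
This proves (a). Also $Q_j=Z\cup Z'\cup\operatorname{conv}\{p,q,r\}$, so (1) gives (b).

*(d).* Keep this notation. The polygon $Y+kD_j$ is cut out by inequalities whose outer normals are $\pm e_1$, $\pm e_2$, and the upward normals of $[p,q]$ and $[q,r]$. Each of these functionals attains its maximum over $Z$, or its maximum over $Z'$, at a point of $D_j$. That point is $(q_1,-\rho)$ for $-e_2$, and $q$ for the others. So every point of $(Y+kZ)\cap(Y+kZ')$ satisfies all the inequalities. The reverse inclusion is clear.

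*(c).* After a symmetry, $E_j=[p,q]$ is a lower edge with slope in $[-1,0]$ and $q_1-p_1\ge L$. The other edge at $p$ has its outer normal in the open negative quadrant. It is swept left, down, or both, so its polygon lies in $\{z_1\le p_1\}$. The other edge at $q$ has slope in $(-1,1)$. It is swept down, so its polygon lies in $\{z_1\ge q_1\}$. ∎

From now on we fix such a necklace with $L=2N$.

## 4. The base

Put $n=m/2$ and $H(x)=x(n-x)$. Define
$$\Pi=\{(x,y)\in\mathbb Z^2:0\le x\le n,\ |y|\le H(x)\},\qquad h(x,y)=H(x)-|y|.$$
The $m$ points of $\Pi$ with $h=0$ are the *rim points*. List them cyclically as $v_j$, $j\in\mathbb Z/m$. Since $H$ is strictly concave, they are the vertices of $\operatorname{conv}\Pi$. Each edge $[v_j,v_{j+1}]$ contains no other lattice point. Hence, for $i\in\{j-1,j,j+1\}$,
$$u,u'\in\Pi\ \text{ and }\ u+u'=v_i+v_j\quad\Longrightarrow\quad\{u,u'\}=\{v_i,v_j\}.\tag{2}$$

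Let $B=\Pi\times\{0,1\}$. We call $t$ the *level* of $(u,t)\in B$. Choose $w:\Pi\to\mathbb N$ that vanishes on the rim and is positive and injective elsewhere. For $u=(x,y)$ put
$$U(u,t)=\Lambda^3h(u)+\Lambda^2x\,h(u)-\Lambda\,h(u)^2+t\,w(u).$$
Take the integer $\Lambda$ so large that $U\ge0$ and that sums $U(b)+U(b')$ compare as the corresponding sums of the vectors $(h,\,xh,\,-h^2,\,tw)$ compare lexicographically. Note that $U=0$ over the rim.

A pair of distinct points $b,b'\in B$ is *improvable* if there are $c,c'\in B$ with
$$c+c'=b+b'\qquad\text{and}\qquad U(c)+U(c')>U(b)+U(b').$$
A set or multiset is *stable* if it contains no improvable pair. By (2), a pair lying over equal or adjacent rim points is stable. In particular, the pairs
$$\delta_j=\{(v_j,1),(v_{j+1},0)\},\qquad\delta'_j=\{(v_j,0),(v_{j+1},1)\}$$
are stable. They have the same sum, being the diagonals of a unit square.

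**Lemma 5.**

- **(a)** Let $V\subset B$ be stable, with projection $\overline V\subset\Pi$. Then $\overline V$ is contained in an affine lattice basis of $\mathbb Z^2$, and its rim points lie in some $\{v_j,v_{j+1}\}$. If two distinct points of $\overline V$ each occur in $V$ at both levels, then both are rim points.
- **(b)** Two stable multisets with the same size and sum have the form $F+k\delta_j$ and $F+k\delta_j'$, for some multiset $F$, some $j$, and some $k\ge0$.
- **(c)** A multiset is stable if and only if it maximizes $\sum U$ among the multisets of its size and sum.

*Proof.* We first record five restrictions on a stable set. In the first four we move two projections and keep their levels.

**(i)** The $y$-coordinates do not take both signs. If $y>0>y'$, replacing them by $y-1,y'+1$ increases $\sum h$. By symmetry, assume from now on that all $y\ge0$.

**(ii)** The $x$-coordinates lie in some $\{i,i+1\}$. Suppose that $(x,y)$ and $(x',y')$ occur with $x'\ge x+2$. Then $H(x+1)+H(x'-1)>H(x)+H(x')$. So $y+y'$ can be split into admissible nonnegative coordinates in the columns $x+1$ and $x'-1$, and this increases $\sum h$.

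**(iii)** Within a column, the $y$-coordinates differ by at most $1$. Otherwise move two of them one step towards each other. This preserves $\sum h$ and $\sum xh$ and decreases $\sum h^2$.

**(iv)** Either all points in column $i$ have $y=H(i)$, or all points in column $i+1$ have $y=0$. Otherwise raise a point of column $i$ and lower a point of column $i+1$ by one step. This preserves $\sum h$ and increases $\sum xh$.

**(v)** If $(u,0)$ and $(u',1)$ occur, then $w(u)\le w(u')$. Otherwise exchange the two levels.

By (ii)–(iv), $\overline V$ consists of at most two consecutive points of one column and at most one point of an adjacent column. With (i), this gives the first two assertions of (a). If $u\ne u'$ both occur at both levels, then $w(u)=w(u')$ by (v), so both are rim points.

For (b), fix the size and the sum, and let $y_{\rm tot}$ be the sum of the $y$-coordinates, say $y_{\rm tot}\ge0$. By (i), all $y\ge0$. By (ii), the number of points in each column is determined. If column $i$ has $k_0$ points, then by (iv) their $y$-coordinates add up to $\min(y_{\rm tot},k_0H(i))$. By (iii), the projected multiset is now determined.

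The number of points of level $1$ is fixed, and by (v) they are points with the largest values of $w$. The only remaining freedom is the distribution of levels among the copies of two adjacent rim points. This proves (b).

For (c), a maximizer is clearly stable. By (b), all stable multisets of the given size and sum have the same $\sum U$. ∎

## 5. The polytope and its normality

Embed $B$ in $\mathbb Z^3\times\{0\}\subset\mathbb Z^4$. Put $*=(0,0,0,1)$, $B^*=B\cup\{*\}$ and $U(*)=0$. A multiset in $B^*$ is stable if its part in $B$ is stable. The multiplicity of $*$ is the last coordinate of the sum, so Lemma 5(b) and (c) hold for $B^*$ too.

Let $W=[-1,1]^2$. For $b\in B^*$ define
$$X_b=\begin{cases}Z_j&\text{if }b=(v_j,1),\\ [0,1]^2&\text{if }b=*,\\ 4\rho\,U(b)\,W&\text{otherwise.}\end{cases}$$
In particular $X_{(v_j,0)}=\{0\}$. Our polytope is
$$P=\operatorname{conv}\bigcup_{b\in B^*}\{b\}\times X_b\ \subset\ \mathbb R^4\times\mathbb R^2.$$
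It has dimension six. We call $b$ the *base point* of $(b,z)$.

For $b\in B$, the polygon $X_b$ lies in $(4\rho U(b)+\rho)W$ and contains a translate of $4\rho U(b)W$ by a vector in $\rho W$. Since $U$ is integer valued, if $c,c'$ improve the pair $b,b'$, then
$$X_b+X_{b'}\ \subset\ \bigl(4\rho(U(b)+U(b'))+2\rho\bigr)W\ \subset\ X_c+X_{c'}.\tag{3}$$

**Proposition 6.** Every lattice point of $kP$ is a sum of $k$ points $(b,z)$ with $z\in X_b\cap\mathbb Z^2$ whose base points form a stable multiset.

This proves Theorem 1(1). The case $k=1$ shows that these points $(b,z)$ are all the lattice points of $P$.

*Proof.* Let $(\beta,\zeta)\in\mathbb Z^4\times\mathbb Z^2$ lie in $kP$. Write
$$(\beta,\zeta)=\sum_{b\in B^*}\lambda_b(b,z_b),\qquad\lambda_b\ge0,\quad\sum_b\lambda_b=k,\quad z_b\in X_b.$$
By compactness we may choose a representation that maximizes $\sum\lambda_bU(b)$.

The support $V$ of $\lambda$ is stable. Otherwise (3) lets us move a small weight from an improvable pair $b,b'$ to a better pair $c,c'$. By convexity of $X_c$ and $X_{c'}$, the result is again a representation of the above form, contradicting maximality.

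By Lemma 5(a), there is a $j$ such that each $X_b$ with $b\in V$ is $Z_j$, $Z_{j+1}$ or a box. By Lemma 4(a), Lemma 3 applies to any sum of these polygons and $Q_j$. If all $\lambda_b$ are integers, we apply it to $\zeta\in\sum\lambda_bX_b$ and are done.

Suppose some $\lambda_b$ is not an integer. The numbers $\lambda_*$ and $\sum_u\lambda_{(u,1)}$ are coordinates of $\beta$, so they are integers. Each $\lambda_{(u,0)}+\lambda_{(u,1)}$ is also an integer, because the projection of $V\cap B$ lies in an affine lattice basis. So nonintegral weights occur only over points present at both levels, and they occur over at least two such points. By Lemma 5(a), these points are exactly $v_j$ and $v_{j+1}$.

The fractional parts of the weights are therefore $\theta$ on both points of $\delta_j$ and $1-\theta$ on both points of $\delta_j'$, for some $0<\theta<1$. It follows that $\sum\lfloor\lambda_b\rfloor=k-2$, that $\beta-\sum\lfloor\lambda_b\rfloor b$ is the common sum of $\delta_j$ and $\delta_j'$, and that
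$$\zeta\in\sum_b\lfloor\lambda_b\rfloor X_b+\theta Z_j+(1-\theta)Z_{j+1}\ \subset\ \sum_b\lfloor\lambda_b\rfloor X_b+Q_j.$$

Decompose $\zeta$ by Lemma 3, and let $z$ be the summand in $Q_j$. By Lemma 4(b), $z\in Z_j$ or $z\in Z_{j+1}$. In the first case we take $((v_j,1),z)$ and $((v_{j+1},0),0)$ as the last two points. In the second case we take $((v_{j+1},1),z)$ and $((v_j,0),0)$. All base points used lie in $V$. ∎

## 6. The degree of a Gröbner basis

We now prove Theorem 1(2). We use the following names for some of the variables of $S$:

- $\xi_{j,z}$ for the point $((v_j,1),z)$, where $z\in Z_j\cap\mathbb Z^2$;
- $\eta_j$ for the point $((v_j,0),0)$;
- $g_q$ for the point $(*,q)$, where $q\in\{0,1\}^2$.

A *$g$-monomial* is a monomial in the four variables $g_q$. Fix a term order $\prec$, and extend it to a multiplicative total order on Laurent monomials.

**Step 1: the group relaxation.** Choose a variable dividing the leading term of $g_{00}g_{11}-g_{10}g_{01}$, and let $\sigma$ index the other three. Then $\sigma$ is a triangle of the regular triangulation of the unit square induced by $\prec$, and it is an affine lattice basis.

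For $(k,z)\in\mathbb Z\times\mathbb Z^2$, let $g(k,z)$ be the unique Laurent monomial $\prod_{q\in\sigma}g_q^{a_q}$ with $\sum a_q=k$ and $\sum a_qq=z$. This is a group homomorphism. By the choice of $\sigma$, we have $g_q\succeq g(1,q)$ for all four $q$. Hence
$$g_{q_1}\cdots g_{q_k}\succeq g(k,\,q_1+\dots+q_k).\tag{4}$$

For $z\in Z_j\cap\mathbb Z^2$ define the relaxed cost
$$\mu(j,z)=\xi_{j,z}\,\eta_j^{-1}\,g(0,-z).$$
All these Laurent monomials are distinct, and they all have the same multidegree.

**Step 2: the most expensive polygon.** For each $j$, let $z^j$ minimize $\mu(j,\cdot)$. Fix the $j$ for which $\mu(j,z^j)$ is largest. By Lemma 4(c) with $L=2N$, there is an $i\in\{j-1,j+1\}$ such that
$$\|z-z^j\|_\infty\ge N\qquad\text{for all }z\in Z_i.\tag{5}$$

Let $G$ be a high power of $\prod_{q\in\sigma}g_q$. Put
$$\nu=\eta_i\eta_j\,G\,g(0,z^j),\qquad f=\mu(j,z^j)\,\nu=\xi_{j,z^j}\,\eta_i\,G.$$
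Since the power is high,
$$\mu(i,z^i)\,\nu=\xi_{i,z^i}\,\eta_j\,G\,g(0,z^j-z^i)$$
has no negative exponents. It has the multidegree of $f$, and it is smaller than $f$ by the choice of $j$. So $f$ is nonstandard.

**Step 3: the monomials below $f$.** A monomial with the multidegree of $f$ has exactly two factors with base point in $B$, and their levels add up to $1$. By (2), it has one of the forms
$$\text{(I)}\quad\xi_{j,z}\,\eta_i\,G',\qquad\qquad\text{(II)}\quad\xi_{i,z}\,\eta_j\,G',$$
where $G'$ is a $g$-monomial. In case (I), inequality (4) gives $G'\succeq G\,g(0,z^j-z)$. Therefore
$$\xi_{j,z}\,\eta_i\,G'\ \succeq\ \mu(j,z)\,\nu\ \succeq\ f.$$
So every monomial of this multidegree that is smaller than $f$ has form (II).

**Step 4: the degree.** Let $f_0$ be a minimal generator of the initial ideal that divides $f$. Let $f_1\prec f_0$ be a monomial with the same multidegree as $f_0$. Then $(f/f_0)f_1\prec f$, so it has form (II). It involves neither $\xi_{j,z^j}$ nor $\eta_i$, so $f/f_0$ is a $g$-monomial. Hence
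$$f_0=\xi_{j,z^j}\,\eta_i\,G_0,\qquad f_1=\xi_{i,z}\,\eta_j\,G_1,$$
where $z\in Z_i$ and $G_0,G_1$ are $g$-monomials of the same degree $e$. Comparing the last two coordinates of the multidegrees shows that $z-z^j$ is a difference of two points of $[0,e]^2$. By (5), $e\ge N$. Thus $\deg f_0\ge N+2$. ∎

## 7. The Koszul property

For a finitely generated graded module $M$ over a standard graded $K$-algebra $A$, let $t^A_i(M)$ be the top degree of $\operatorname{Tor}^A_i(M,K)$. Put $\operatorname{reg}_AM=\sup_i\,(t_i^A(M)-i)$. The algebra $A$ is *Koszul* if $\operatorname{reg}_AK=0$. We use four standard facts.

- **(K1)** A quotient of a polynomial ring is Koszul if its degeneration with respect to a term order or a weight is Koszul. In particular, a Gröbner basis of degree at most $2$ suffices. (See the deformation argument in [CDR, §2].)
- **(K2)** If $A$ is Koszul and $A'$ is a quotient algebra with $\operatorname{reg}_AA'\le1$, then $A'$ is Koszul [CDR, §3.2].
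- **(K3)** If $A$ is Koszul and $I$ is the kernel of a graded retraction of $A$ onto a subalgebra, then $\operatorname{reg}_AI\le1$ [OHH, Proposition 1.4].
- **(K4)** If $A'$ is a quotient algebra of $A$ and $M$ is an $A'$-module, then the change of rings spectral sequence gives
$$t_i^A(M)\le\max_{p+q=i}\bigl(t_p^{A'}(M)+t_q^A(A')\bigr).$$

The *Cayley ring* of lattice polygons $X_1,\dots,X_k$ is the span of the monomials $\tau^as^z$ with $a\in\mathbb N^k$ and $z\in(\sum a_iX_i)\cap\mathbb Z^2$. It is graded by $\sum a_i$. For corner polygons it is generated in degree one, by Lemma 3.

**Lemma 7.** The Cayley ring of a family of corner polygons is Koszul.

*Proof.* Call a monomial *locally standard* if all its divisors of degree at most $2$ are standard. Standard monomials are locally standard. So if a locally standard monomial is determined by its multidegree $(a,z)$, the initial ideal is generated in degree at most $2$, and (K1) applies.

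*Triangles.* Order the triangles $T_\alpha$ as in Lemma 3. Use variables $e_{\alpha,z}$ for $z\in T_\alpha\cap\mathbb Z^2$. Declare $e_{\alpha,z}$ smaller than $e_{\beta,z'}$ if $\alpha<\beta$, or if $\alpha=\beta$ and $z$ is lexicographically larger than $z'$. Use the degree reverse lexicographic order.

Let $e_{\alpha,z}$ be the smallest factor of a locally standard monomial of multidegree $(a,q)$, and let $e_{\beta,z'}$ be any other factor. Then $z=\gamma_\alpha(z+z')$, since otherwise (G) gives a smaller monomial with the multidegree of $e_{\alpha,z}e_{\beta,z'}$. This equality says exactly two things:

- $z_1=a_\alpha$ or $z'_1=0$;
- $z$ is the top lattice point in its column of $T_\alpha$, or $z_2'=0$.

These conditions are preserved when we add up all the $z'$. So $z=\gamma_\alpha(q)$. The multidegree thus determines the smallest factor, and by induction the whole monomial.

*General case.* Translations do not change the ring, so write $X_i=\sum_{\alpha\in J_i}T_\alpha$ with disjoint nonempty index sets $J_i$. Present the ring with one variable $y_{i,\zeta}$ for each tuple $\zeta\in\prod_{\alpha\in J_i}(T_\alpha\cap\mathbb Z^2)$. Put $\pi(y_{i,\zeta})=\prod_\alpha e_{\alpha,\zeta_\alpha}$, and extend $\pi$ multiplicatively.

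Order each $T_\alpha\cap\mathbb Z^2$ linearly. For each $i$ the tuples then form a distributive lattice under the componentwise order. Compare monomials first by their images under $\pi$. Break ties reverse lexicographically along a linear extension of these lattice orders. As in [H], incomparable tuples satisfy
$$y_{i,\zeta}\,y_{i,\zeta'}\succ y_{i,\zeta\wedge\zeta'}\,y_{i,\zeta\vee\zeta'}.$$

Let $f$ be locally standard. Every quadratic divisor of $\pi(f)$ divides $\pi(f')$ for some divisor $f'$ of $f$ of degree at most $2$. The monomial $\pi(f')$ is standard, since a smaller monomial of its multidegree would lift to a smaller monomial with the multidegree of $f'$. So $\pi(f)$ is locally standard, and hence determined by the multidegree of $f$. For each $i$, the tuples occurring in $f$ form a chain, so $\pi(f)$ determines $f$. ∎

### Proof of Theorem 1(3)

**Degeneration.** Call a monomial of $S$ stable if its base points form a stable multiset. Let $J$ be the ideal generated by the unstable monomials and by the differences of stable monomials of equal multidegree.

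Give each variable over $b$ the weight $\omega=c-U(b)$, where $c>\max U$. By Proposition 6 and Lemma 5(c), the stable monomials of each multidegree are exactly those of least weight. So $J\subset\operatorname{in}_\omega(I_P)$. In each multidegree of $K[P]$, the quotient $S/J$ has dimension at most one, so $J=\operatorname{in}_\omega(I_P)$. By (K1), it suffices to show that $R=S/J$ is Koszul.

Call $V\subset B^*$ *closed* if, for all $j$, it contains $\delta_j$ exactly when it contains $\delta_j'$. For closed $V$, let $R_V\subset R$ be the span of the stable monomials with all base points in $V$. By Lemma 5(b), this property of a stable monomial depends only on its multidegree. The other stable monomials span an ideal, so $R_V$ is an algebra retract of $R$.

We show by induction on $|V|$ that $R_V$ is Koszul for every closed $V$. The case $V=B^*$ is the assertion.

**Case 1: $V$ is stable.** Let $C$ be the Cayley ring of $(X_b)_{b\in V}$. It is Koszul by Lemmas 5(a), 4(a) and 7, and it surjects onto $R_V$. If $V$ contains no $\delta_j$, this map is an isomorphism by Lemma 5(b).

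Otherwise $V$ contains $\delta=\delta_j$ and $\delta'=\delta_j'$ for exactly one $j$. Regard $\delta$ and $\delta'$ as vectors in $\mathbb N^V$, and put $Y_a=\sum_ba_bX_b$ for $a\in\mathbb N^V$. By Lemmas 5(b) and 4(d), the kernel of $C\to R_V$ is spanned by the elements
$$(\tau^{k\delta}-\tau^{k\delta'})\,\tau^as^z,\qquad k\ge1,\quad z\in(Y_a+kD_j)\cap\mathbb Z^2.$$

Let $M$ be the $C$-module spanned by the monomials $\tau^as^z$ with $z\in(Y_a+D_j)\cap\mathbb Z^2$. The displayed element equals
$$(\tau^\delta-\tau^{\delta'})\sum_{l=0}^{k-1}\tau^{a+l\delta+(k-1-l)\delta'}s^z.$$
Each term of the sum lies in $M$, because $D_j=Z_j\cap Z_{j+1}$. Conversely, $(\tau^\delta-\tau^{\delta'})M$ lies in the kernel. So the kernel is $(\tau^\delta-\tau^{\delta'})M\cong M(-2)$.

Let $C^+$ be the Cayley ring obtained by adjoining $D_j$ to the family, with new variable $\tau_0$. It is Koszul by Lemmas 4(a) and 7. The ideal of elements of positive $\tau_0$-degree is the kernel of a retraction onto $C$, so it has regularity at most $1$ by (K3). The part of its minimal free resolution in $\tau_0$-degree one is a $C$-free resolution of $\tau_0M\cong M(-1)$. Hence $\operatorname{reg}_CM\le0$. It follows that $\operatorname{reg}_CR_V\le1$, and $R_V$ is Koszul by (K2).

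**Case 2: $V$ contains an improvable pair $b,b'$.** We find proper closed subsets $V_1,V_2$ with union $V$ such that every pair from $(V_1\setminus V_2)\times(V_2\setminus V_1)$ is improvable.

Suppose first that one of the two points, say $b$, does not lie over the rim. Take
$$V_1=V\setminus\{b\},\qquad V_2=\{c\in V:\{b,c\}\text{ is stable}\}.$$
The set $V_1$ is clearly closed. By Lemma 5(c), $\delta_j\cup\{b\}$ is stable if and only if $\delta_j'\cup\{b\}$ is, so $V_2$ is closed too.

Otherwise $b$ and $b'$ lie over distinct nonadjacent rim points. Say $b$ lies over $v_j$. Obtain $V_1$ from $V$ by deleting the points over $v_j$. Obtain $V_2$ from $V$ by deleting the points over all rim points other than $v_{j-1},v_j,v_{j+1}$. Both sets are closed, and Lemma 5(a) gives the required improvability.

Put $A=R_V$, $A_k=R_{V_k}$ for $k=1,2$, and $A_0=R_{V_1\cap V_2}$. Let $I_k$ be the kernel of the retraction $A_k\to A_0$. Every stable multiset in $V$ lies in $V_1$ or in $V_2$. Therefore
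$$A=A_0\oplus I_1\oplus I_2,\qquad I_1I_2=0,\qquad A/I_2=A_1,\qquad A/I_1=A_2.$$
By induction $A_1$ and $A_2$ are Koszul, so $\operatorname{reg}_{A_k}I_k\le1$ by (K3).

We claim that $t_i^A(A_k)\le i$ for $k=1,2$ and all $i$. This is clear for $i=0$. If it holds up to $i$, then (K4) gives
$$t^A_{i+1}(A_1)=t_i^A(I_2)\le\max_{p+q=i}\bigl(t_p^{A_2}(I_2)+t_q^A(A_2)\bigr)\le i+1,$$
and symmetrically for $A_2$. This proves the claim. Finally, (K4) with $A'=A_1$ and $M=K$ gives $t_i^A(K)\le i$. So $A$ is Koszul. ∎

## 8. What remains open

Our construction does not decide Conjecture A for polytopes of dimension $3$, $4$ or $5$, or for smooth polytopes. It also does not decide [HT, Problem 5.1], which asks for an initial ideal without embedded primes. That property is weaker than being Cohen–Macaulay.
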